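\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\divg}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[White noise for the 2D Stokes-transport system]{Global flow with white noise density for the 2D Stokes-transport system and fluctuations of sedimenting particles}
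\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D Stokes-transport system, with no diffusion and no stochastic forcing, when the initial density is a spatial white noise. The density is then a distribution of regularity below $-1$, and the velocity gradient is not a function. By means of a good unknown for the linearized equation and a commutator estimate on the Gaussian space, we construct a global deterministic flow that preserves the white noise, and we prove that it gives the only solution whose laws have locally bounded $L^r$ densities, $r>1$, with respect to the white noise. The Liouville operator is essentially skew-adjoint, and the Galerkin approximations converge without extraction of a subsequence. As an application, we consider $N$ identical sedimenting point particles with independent uniform initial positions, and show that their density fluctuations converge to this nonlinear flow on the time scale $\sqrt N$.
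\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the 2D Stokes-transport system
\begin{equation}\label{ST}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta=0,\\
-\Delta u+\nabla \mathsf p=\theta\,\mathbf e,\qquad \divg u=0,\\
\theta|_{t=0}=\theta_0,
\end{cases}
\end{equation}
where $x\in\T^2=(\R/2\pi\Z)^2$, $t\in\R$, and the unit vector $\mathbf e$ points along gravity. The scalar $\theta$ is the deviation of the density from its mean, $u$ is the velocity, normalized to have zero mean, and $\mathsf p$ is the pressure. System \eqref{ST} is the infinite Prandtl number form of the Boussinesq equations without heat conduction. It is also the macroscopic law for a dilute cloud of inertialess particles settling in a viscous fluid, as was proved in three dimensions by H\"ofer \cite{Hof18} and Mecherbet \cite{Mec19}.

Solving the Stokes equations gives
\begin{equation}\label{def:K}
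u=K\theta,\qquad \widehat{K\theta}(k)=m(k)\widehat\theta(k),\qquad m(k)=\frac{(k^\perp\cdot\mathbf e)\,k^\perp}{|k|^4},\quad m(0)=0,
\end{equation}
so that \eqref{ST} is an active scalar equation whose velocity gains two derivatives. Its Cauchy problem is well understood when the density is a function. Global well-posedness for bounded densities was proved by Leblond \cite{Leb22} in bounded domains and in a strip, and by Grayer \cite{Gra23} in the plane. Mecherbet and Sueur \cite{MS22} treated unbounded densities in Lebesgue spaces on $\R^3$.

These results say nothing about a well-stirred suspension. If $N$ particles are placed independently and uniformly, the mean-field density is constant and does not move. The flow is driven instead by the density fluctuations, which have relative size $N^{-1/2}$ and, once rescaled, converge to a white noise. Caflisch and Luke \cite{CL85} observed that they create large velocity fluctuations, and Hinch \cite{Hin88} described the resulting convection by a scaling argument. Duerinckx and Gloria \cite{DG22} gave a rigorous analysis of the velocity fluctuations for a frozen random configuration. The time evolution has been modelled by adding an effective diffusion and a random current to the transport equation \cite{LRFB98}. For the particles themselves, the fluctuations need a time of order $\sqrt N$, in mean-field units, to rearrange the suspension. On this time scale they formally solve the full nonlinear system \eqref{ST} with white noise data.

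Solutions of inviscid fluid equations with white noise data go back to Albeverio and Cruzeiro \cite{AC90}, who constructed them for the 2D Euler equations. Their result was extended to the averaged Euler equations by Symeonides \cite{Sym16}, and to the modified SQG equations by Nahmod, Pavlovi\'c, Staffilani and Totz \cite{NPST18}. Flandoli \cite{Fla18}, and Flandoli and Saal \cite{FS19}, obtained such solutions as limits of random point vortices. A general existence theorem is due to Ammari, Farhat and Sohinger \cite{AFS23}. None of these works proves uniqueness, and the approximations in them are only shown to converge along subsequences. As explained in \cite{NPST18}, the theory of flows on Wiener space by Ambrosio and Figalli \cite{AFi09} does not apply, because the nonlinearity is far from the Cameron--Martin space. Uniqueness is known after one adds viscosity and a matching noise \cite{DD02,AFe04}; see also \cite{AFe02} for the related problem of uniqueness of the generator. For the Stokes-transport system we are led to the following question:
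\begin{equation}\label{Ques}
\text{does a white noise $\theta_0$ determine the solution of \eqref{ST} for all time?}
\end{equation}
The velocity $K\theta_0$ has energy spectrum $|k|^{-3}$, and its gradient is a logarithmically correlated Gaussian field. This is the borderline spectrum in the predictability argument of Lorenz \cite{Lor69}, according to which, for any shallower power law, errors at arbitrarily small scales reach the large scales in finite time.

The aim of this paper is to answer \eqref{Ques} affirmatively, and to deduce the limit of the particle system.

Let $\cX$ be the space of real distributions in $H^{-4}(\T^2)$ with zero mean. The white noise $\mu$ is the centered Gaussian measure on $\cX$ such that $\E[\widehat\theta(k)\widehat\theta(l)]=1_{\{k+l=0\}}$ for $k,l\neq0$. The nonlinearity $B(\theta)=-\divg(\theta K\theta)$ is defined by
\begin{equation}\label{def:B}
\widehat{B(\theta)}(q)=-i\sum_{k\in\Z^2}\big(q\cdot m(k)\big)\,\widehat\theta(k)\,\widehat\theta(q-k).
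\end{equation}
The series converges in $L^2(\mu)$, and $B\in L^p(\mu;H^{-3})$ for every $p<\infty$ (see Lemma \ref{lem:B}).

\begin{definition}\label{def:sol}
A random element $\theta$ of $C([0,T];\cX)$ is an admissible solution of \eqref{ST} if the law of $\theta(t)$ is $\rho_t\mu$, with $\sup_{t\le T}\|\rho_t\|_{L^r(\mu)}<\infty$ for some $r>1$, and if almost surely
\begin{equation}\label{eq:int}
\theta(t)=\theta(0)+\int_0^tB(\theta(s))\,\dd s\qquad\text{for all } t\in[0,T].
\end{equation}
\end{definition}

By the condition on the laws, the integral converges almost surely in $H^{-3}$ and does not depend on the version of $B$. We denote by $\cC$ the set of cylinder functions $F(\theta)=\varphi(\la\theta,\phi_1\ra,\dots,\la\theta,\phi_d\ra)$, where $\varphi$ is smooth and bounded with all its derivatives, and the $\phi_l$ are real trigonometric polynomials with zero mean. We write $\D F=\sum_l(\partial_l\varphi)\phi_l$ for the $L^2$-gradient of $F$, and $\Pi_J$ for the projection onto the frequencies $0<|k|\le J$. The space $C(\R;\cX)$ carries the topology of locally uniform convergence.

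Our first theorem settles question \eqref{Ques}.

\begin{theorem}\label{thm:flow}
There is a Borel map $\Phi:\cX\to C(\R;\cX)$ such that, for $\mu$-almost every $\theta_0$, the path $\theta(t)=\Phi_t(\theta_0)$ starts at $\theta_0$, belongs to $C(\R;H^{-1-\epsilon})$ for every $\epsilon>0$, and satisfies \eqref{eq:int} for all $t\in\R$. Each $\Phi_t$ preserves $\mu$, and $\Phi_{t+s}=\Phi_t\circ\Phi_s$ almost everywhere. In addition, the following statements hold.
\begin{enumerate}[(1)]
\item Every admissible solution satisfies $\theta(t)=\Phi_t(\theta(0))$ for all $t\in[0,T]$, almost surely.
\item The Galerkin approximations, defined by
\begin{equation}\label{eq:Gal}
\partial_t\theta^J+\Pi_J(K\theta^J\cdot\nabla\theta^J)=0,\qquad\theta^J(0)=\Pi_J\theta_0,
\end{equation}
converge to $\Phi(\theta_0)$ in $C(\R;\cX)$, in $\mu$-measure, as $J\to\infty$.
\item The Liouville operator $\cB F=\la B,\D F\ra$, with domain $\cC$, is essentially skew-adjoint in $L^2(\mu)$.
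\item There is $t_0>0$ such that, for all $F\in\cC$, $|t|\le t_0$ and $L\ge1$,
\begin{equation*}
\big\|F\circ\Phi_t-\E[F\circ\Phi_t\mid\Pi_L\theta_0]\big\|_{L^2(\mu)}\le C_FL^{-1/2}.
\end{equation*}
\end{enumerate}
\end{theorem}

We next turn to the particles. The periodic Stokeslet $W(x)=\sum_km(k)e^{ik\cdot x}$ belongs to $L^2\cap W^{1,1}(\T^2)$. Let $W_N\in L^2\cap W^{1,1}$ be real, divergence-free vector fields with zero mean such that $W_N\to W$ in $L^2$. The choice $W_N=W$ describes point particles, and a mollification of $W$ describes particles with a small core. In the frame moving with the common settling velocity, and with time measured in units of $\sqrt N$, the positions obey
\begin{equation}\label{eq:part}
\dot X_i=\frac1{\sqrt N}\sum_{j\ne i}W_N(X_i-X_j),\qquad 1\le i\le N.
\end{equation}
The right-hand side is a divergence-free $W^{1,1}$ vector field on $\T^{2N}$. By the theorem of DiPerna and Lions \cite{DL89}, such a field generates a measure-preserving flow, almost all of whose trajectories are absolutely continuous solutions of the differential equation. We use this flow to solve \eqref{eq:part}.

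\begin{theorem}\label{thm:part}
Let $X_1(0),\dots,X_N(0)$ be independent and uniformly distributed on $\T^2$, and set
\begin{equation*}
\theta^N(t)=\frac1{\sqrt N}\sum_{i=1}^N\big(\delta_{X_i(t)}-1\big),
\end{equation*}
where $1$ stands for the uniform probability measure. Then $\theta^N$ converges in law in $C(\R;\cX)$ to $\Phi(\theta_0)$, where $\theta_0$ has law $\mu$. If the initial data are coupled so that $\theta^N(0)\to\theta_0$ in $\cX$ in probability, then $\theta^N\to\Phi(\theta_0)$ in probability.
\end{theorem}

Thus, in two dimensions and on this time scale, the particles generate no additional diffusion or noise. All the randomness of the limit is contained in its initial value.

\begin{remark}\label{rem:m}
After a harmless modification in $\{|\xi|<1\}$, the Stokes multiplier is smooth on $\R^2$ and satisfies
\begin{equation}\label{hyp:m}
m(0)=0,\qquad m(-\xi)=\overline{m(\xi)},\qquad\xi\cdot m(\xi)=0,\qquad|\partial^\alpha m(\xi)|\le C_\alpha(1+|\xi|)^{-2-|\alpha|}.
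\end{equation}
The proofs use nothing else. For instance, they apply when $-\Delta$ in \eqref{ST} is replaced by $-\Delta+a(-\Delta)^{1/2}+b$ with $a,b\ge0$, which covers the Brinkman law and a viscous film coupled to a surrounding fluid. Since $-m$ also satisfies \eqref{hyp:m}, every statement for positive times has a counterpart for negative times.
\end{remark}

\begin{remark}
Uniqueness is asserted in the class of Definition \ref{def:sol}. Some restriction of this kind is needed, since $B$ is only defined $\mu$-almost everywhere. The method does not reach the 2D Euler equations or the 3D Stokes-transport system, for which the velocity generated by white noise is much rougher. System \eqref{eq:part} contains only pair interactions, and we do not treat rigid particles.
\end{remark}

The main obstacle in the proof is a loss of one full derivative in the linearized equation
\begin{equation*}
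\partial_t\zeta+u\cdot\nabla\zeta+K\zeta\cdot\nabla\theta=0.
\end{equation*}
Even for smooth $\zeta$, the last term lies in $H^s$ only for $s<-2$. On the other hand, the usual product rules define $\theta K\zeta$ only for $\zeta\in H^s$ with $s>-1$. For an odd multiplier, the high frequency interactions in $\theta K\zeta+\zeta K\theta$ would cancel to leading order. The Stokes multiplier is even, and they add up. An energy argument of Yudovich type \cite{Yud63} for the difference of two solutions therefore does not close.

To recover the derivative, we introduce the displacement field $\eta$ and the good unknown $\Gamma$ by
\begin{equation*}
\partial_t\eta+u\cdot\nabla\eta-\eta\cdot\nabla u=K\zeta,\qquad\Gamma=\zeta+\eta\cdot\nabla\theta .
\end{equation*}
This is the device of Alinhac \cite{Ali89}, combined with the commutation of transported vector fields that underlies the striated estimates of Chemin \cite{Che91}. The unknown $\Gamma$ is transported by $u$, and $\eta$ is driven by the commutator $[\eta\cdot\nabla,K]\theta$. Chae, Miao and Xue \cite{CMX22} estimated a commutator of this kind for bounded temperatures, and we use the same kernel argument for its low-high part. For white noise, with $K$ truncated at frequency $2^n$, we show that the commutator acts on $\eta$ with norm $O(n)$ in a space close to $H^1$. Hence the derivative of the truncated flow grows only like $2^{Cnt}$.

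This bound does not by itself give convergence, because the truncation error of the velocity is not small in $H^1$. The second step uses the Gaussian measure. We transport an observable by the truncated flow, and then smooth it by an Ornstein--Uhlenbeck semigroup whose rate at frequency $k$ is $|k|^3$. An identity of Ambrosio and Trevisan \cite{AT14} reduces the resulting commutator to a bilinear form in first derivatives. With the rate $|k|^3$, the missing derivative is shared equally between the two arguments of this form, and we gain a small positive power of the smoothing parameter. The same computation gives no gain for the rates $|k|^2$ or $|k|^4$. For a short time the gain beats $2^{Cnt}$, and the result can be iterated.

Section \ref{sec:prel} collects the notation and the auxiliary estimates. The derivative of the truncated flow is bounded in Section \ref{sec:lin}, and uniqueness is proved in Section \ref{sec:uniq}. In Section \ref{sec:flow} we complete the proofs of both theorems. The two deterministic lemmas are proved in Section \ref{sec:comm}, and a Gaussian estimate is proved in the appendix.

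\section{Preliminaries and auxiliary estimates}\label{sec:prel}

\subsection{Dyadic decomposition and related estimates}

The torus carries its uniform probability measure. We write $\la f,g\ra=\int fg$, $\widehat f(k)=\la f,e^{-ik\cdot x}\ra$, $\Lambda=(-\Delta)^{1/2}$ and
$\|f\|_{H^s}^2=|\widehat f(0)|^2+\sum_{k\neq0}|k|^{2s}|\widehat f(k)|^2$.
Constants may depend on those in \eqref{hyp:m}. They never depend on $J$, and they depend on $n$ only when this is indicated.

Fix a radial $\chi\in C_c^\infty(\R^2;[0,1])$ that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Let $S_j$ be the Fourier multiplier with symbol $\chi(2^{-j}\xi)$ for $j\ge0$, let $S_j=0$ for $j<0$, and put $\Delta_j=S_j-S_{j-1}$. We also fix a radial $\psi\in C_c^\infty(\R^2\setminus\{0\})$ that equals $1$ for $2^{-4}\le|\xi|\le4$.

Besides Bernstein's inequality, we use two standard facts (see \cite[Chapter 2]{BCD11}). First, if $f_j$ has spectrum in $\{|k|\le 2^{j+5}\}$ and $s>0$, then
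\begin{equation}\label{eq:sum}
\Big\|\sum_{j\ge0}f_j\Big\|_{H^s}^2\le C_s\sum_{j\ge0}2^{2js}\|f_j\|_{L^2}^2.
\end{equation}
Second, if $T$ is the convolution with a Schwartz function $h$ on $\R^2$, then
\[
[w\cdot\nabla,T]f(x)=\int_{\R^2} h(y)\,(w(x)-w(x-y))\cdot\nabla f(x-y)\,\dd y,
\]
and consequently
\begin{equation}\label{eq:ker}
\|[w\cdot\nabla,T]f\|_{L^2}\le\big\||y|h\big\|_{L^1(\R^2)}\min\big\{\|\nabla w\|_{L^2}\|\nabla f\|_{L^\infty},\ \|\nabla w\|_{L^\infty}\|\nabla f\|_{L^2}\big\}.
\end{equation}

For an integer $n\ge1$ we set $K_n=S_nK$. Its symbol satisfies \eqref{hyp:m} uniformly in $n$. We measure the density and the displacement by
\begin{equation}\label{def:M}
M_n(\theta)=\sup_{j\ge0}\frac{\|\Delta_j\theta\|_{L^\infty}}{2^j\sqrt{n+j}}+\frac1n\sup_{j\ge0}\|\nabla S_jK_n\theta\|_{L^\infty},
\qquad
\|\eta\|_{(n)}=\|\eta\|_{H^1}+4^{-n}\|\eta\|_{H^2}.
\end{equation}
In particular $\|\nabla K_n\theta\|_{L^\infty}\le nM_n(\theta)$. The next two lemmas contain all the harmonic analysis that we need. Their proofs are given in Section \ref{sec:comm}.

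\begin{lemma}\label{lem:comm}
Let $\theta$ be a smooth function and $\eta$ a smooth divergence-free vector field. Then
\begin{equation}\label{eq:comm}
\|[\eta\cdot\nabla,K_n]\theta\|_{(n)}\le C\,nM_n(\theta)\,\|\eta\|_{(n)},
\end{equation}
and for every trigonometric polynomial $\phi$,
\begin{equation}\label{eq:test}
|\la\eta\cdot\nabla\theta,\phi\ra|\le C_\phi\,nM_n(\theta)\,\|\eta\|_{(n)}.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:Q}
For smooth functions $\theta,f,g$ with zero mean, and $u=K_n\theta$, let
\begin{equation}\label{def:Q}
\cQ_\theta(f,g)=\la\Lambda^3f,u\cdot\nabla g\ra+\la\Lambda^3g,u\cdot\nabla f\ra
+\big\la\theta,\,K_n\Lambda^3f\cdot\nabla g+K_n\Lambda^3g\cdot\nabla f\big\ra .
\end{equation}
Then
\begin{equation}\label{eq:Q}
|\cQ_\theta(f,g)|\le CM_1(\theta)\big(\|f\|_{H^{17/8}}\|g\|_{H^{3/2}}+\|f\|_{H^{3/2}}\|g\|_{H^{17/8}}\big).
\end{equation}
\end{lemma}

\subsection{Some lemmas on the white noise}

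Let $E_J=\Pi_J\cX$, with the $L^2$ scalar product. The image $\mu_J$ of $\mu$ under $\Pi_J$ is the standard Gaussian measure on $E_J$. A function on $E_J$ is identified with its composition with $\Pi_J$. We abbreviate $L^p(\mu)$ and $L^p(\mu;H^s)$ to $L^p_\mu$ and $L^p_\mu(H^s)$. For the basic Gaussian inequalities we refer to \cite{Bog98}. Put
\begin{equation*}
B_n(\theta)=-\divg(\theta K_n\theta),\qquad B_{n,J}(\theta)=\Pi_JB_n(\Pi_J\theta).
\end{equation*}

\begin{lemma}\label{lem:B}
Let $2\le p<\infty$. For $q\in\Z^2\setminus\{0\}$ and $c\in\ell^2(\Z^2)$,
\begin{equation}\label{eq:chaos}
\Big\|\sum_kc_k\,\widehat\theta(k)\widehat\theta(q-k)\Big\|_{L^p_\mu}\le C_p\|c\|_{\ell^2}.
\end{equation}
Moreover $B\in L^p_\mu(H^{-3})$, and for $J\ge2^{n+2}$,
\begin{equation}\label{eq:B-Bn}
\|B-B_n\|_{L^p_\mu(H^{-3})}+\|B-B_{n,J}\|_{L^p_\mu(H^{-3})}\le C_p2^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
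By Wick's formula, the second moment of the sum in \eqref{eq:chaos} is $\sum_{k\ne0,q}c_k(\overline{c_k}+\overline{c_{q-k}})\le2\|c\|_{\ell^2}^2$. All $L^p$ norms of a Gaussian polynomial of degree two are equivalent, so \eqref{eq:chaos} follows.

Since $\sum_{|k|\ge2^n}|m(k)|^2\lesssim4^{-n}$, the $q$-th Fourier coefficients of $B$, $B_n$ and $B_{n,J}$ are $O(|q|)$ in $L^p_\mu$, and that of $B-B_n$ is $O(2^{-n}|q|)$. The coefficients of $B_n$ and $B_{n,J}$ agree when $|q|\le J/2$, because only frequencies $|k|\le2^{n+1}\le J/2$ occur in $K_n$. We conclude by Minkowski's inequality
$\|f\|_{L^p_\mu(H^{-3})}^2\le\sum_{q\neq0}|q|^{-6}\|\widehat f(q)\|_{L^p_\mu}^2$
and the bound $\sum_{|q|>J/2}|q|^{-4}\lesssim J^{-2}$.
\end{proof}

The following lemma says that $M_n$ is of order one with overwhelming probability. It is proved in the appendix.

\begin{lemma}\label{lem:M}
There is a constant $C_0$ such that, for all $n,J\ge1$, $0\le a\le1$ and $1\le p<\infty$,
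\begin{equation*}
\int e^{anM_n}\,\dd\mu_J\le Ce^{C_0an},\qquad\int M_n^p\,\dd\mu_J\le C_p .
\end{equation*}
\end{lemma}

Let $\cA_J$ be the algebra of smooth functions on $E_J$ which, together with each of their derivatives, grow at most exponentially. On $\cA_J$ we consider the Ornstein--Uhlenbeck semigroup
\begin{equation}\label{def:P}
P_\tau V(\theta)=\int V\big(e^{-\tau\Lambda^3}\theta+(1-e^{-2\tau\Lambda^3})^{1/2}\xi\big)\,\mu_J(\dd\xi).
\end{equation}
It preserves $\cA_J$, is symmetric, and is a contraction on every $L^p_\mu$. Its generator is given by $\cL V=\operatorname{tr}(\Lambda^3\D^2V)-\la\Lambda^3\theta,\D V\ra$ and satisfies
\begin{equation}\label{eq:Dir}
\E[G\,\cL V]=-\E\la\Lambda^3\D G,\D V\ra .
\end{equation}

\begin{lemma}\label{lem:OU}
Let $V\in\cA_J$, $\tau>0$ and $1<p<\infty$. Then
\begin{align}
\|\D P_\tau V\|_{L^p_\mu(H^\sigma)}&\le C\tau^{-(\sigma-1)/3}\|\D V\|_{L^p_\mu(H^1)},&&1\le\sigma\le3,\label{eq:OU1}\\
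\|\D P_\tau V\|_{L^p_\mu(H^\sigma)}&\le C_p\tau^{-\sigma/3}\|V\|_{L^p_\mu},&&\tfrac32\le\sigma\le3.\label{eq:OU2}
\end{align}
\end{lemma}

\begin{proof}
Differentiation of \eqref{def:P} gives $\D P_\tau V=e^{-\tau\Lambda^3}P_\tau\D V$, which implies \eqref{eq:OU1}. Next, let $w\in E_J$. By Gaussian integration by parts, $\la\D P_\tau V,w\ra$ is the integral in \eqref{def:P} with the additional factor $\la\xi,(e^{2\tau\Lambda^3}-1)^{-1/2}w\ra$. H\"older's inequality yields
\begin{equation*}
|\la\D P_\tau V,w\ra|\le C_p\,(P_\tau|V|^p)^{1/p}\,\|(e^{2\tau\Lambda^3}-1)^{-1/2}w\|_{L^2}
\le C_p\,(P_\tau|V|^p)^{1/p}\,\tau^{-\sigma/3}\|w\|_{H^{-\sigma}},
\end{equation*}
because $x^{\sigma/3}(e^{2x}-1)^{-1/2}$ is bounded on $(0,\infty)$ when $\sigma\ge3/2$. Taking the supremum over $w$ and then the $L^p_\mu$ norm, we get \eqref{eq:OU2}.
\end{proof}

\section{Polynomial bound for the derivative of the truncated flow}\label{sec:lin}

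In this section we study the ordinary differential equation
\begin{equation}\label{eq:trunc}
\partial_t\theta=B_{n,J}(\theta)=-\Pi_J(K_n\theta\cdot\nabla\theta),\qquad\theta\in E_J .
\end{equation}
The essential truncation is the one at frequency $2^n$. The parameter $J$ will be much larger, and only serves to keep all computations in finite dimension.

Equation \eqref{eq:trunc} conserves $\|\theta\|_{L^2}$, so it has a global flow $\Phi^{n,J}_t$. Since $m(0)=0$ and $\widehat\theta(0)=0$, the $q$-th Fourier coefficient of $B_{n,J}(\theta)$ does not involve $\widehat\theta(q)$. Hence the vector field has zero divergence, and $\Phi^{n,J}_t$ preserves $\mu_J$.

Let $F\in\cC$, and let $J$ be so large that $F=F\circ\Pi_J$. By the conservation of the norm and Gronwall's inequality, $F_t=F\circ\Phi^{n,J}_t$ belongs to $\cA_J$, with bounds that are uniform for $0\le t\le1$. It solves
\begin{equation}\label{eq:Koop}
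\partial_tF_t=\cB_{n,J}F_t,\qquad\text{where}\quad\cB_{n,J}V=\la B_{n,J},\D V\ra .
\end{equation}

\begin{proposition}\label{prop:grad}
For every $p\in[1,\infty)$ there are $t_0\in(0,1]$ and integers $J_n\ge2^{n+2}$ with the following property. For every $F\in\cC$ and all sufficiently large $n$, the function $F_t=F\circ\Phi_t^{n,J_n}$ satisfies
\begin{equation}\label{eq:grad}
\sup_{0\le t\le t_0}\|\D F_t\|_{L^p_\mu(H^1)}\le C_{F,p}\,2^{n/16}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\theta$ solve \eqref{eq:trunc} on $[0,1]$. Let $\zeta$ solve the linearized equation along $\theta$, with datum $\zeta_0\in E_J$ such that $\|\zeta_0\|_{H^{-1}}\le1$. Put
\begin{equation*}
u=K_n\theta,\qquad v=K_n\zeta,\qquad\cT=\partial_t+u\cdot\nabla,\qquad\Pi^\perp=\mathrm{Id}-\Pi_J .
\end{equation*}
The two equations read
\begin{equation}\label{eq:th-ze}
\cT\theta=\Pi^\perp(u\cdot\nabla\theta),\qquad
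\cT\zeta+v\cdot\nabla\theta=\Pi^\perp(u\cdot\nabla\zeta+v\cdot\nabla\theta).
\end{equation}

\smallskip\noindent
\emph{Step 1: the good unknown.} Let $\eta$ be the smooth solution of
\begin{equation}\label{def:eta}
\cT\eta-\eta\cdot\nabla u=v,\qquad\eta(0)=0 .
\end{equation}
Taking the divergence gives $\cT\divg\eta=0$, so $\eta$ is divergence-free. Equation \eqref{def:eta} also says that $[\cT,\eta\cdot\nabla]=v\cdot\nabla$. Therefore $\Gamma=\zeta+\eta\cdot\nabla\theta$ satisfies
\begin{equation}\label{eq:Gamma}
\cT\Gamma=\mathcal E:=\Pi^\perp(u\cdot\nabla\zeta+v\cdot\nabla\theta)+\eta\cdot\nabla\Pi^\perp(u\cdot\nabla\theta),\qquad\Gamma(0)=\zeta_0 .
\end{equation}
Substituting $v=K_n\Gamma-K_n(\eta\cdot\nabla\theta)$ in \eqref{def:eta}, we find
\begin{equation}\label{eq:eta}
\cT\eta=[\eta\cdot\nabla,K_n]\theta+K_n\Gamma .
\end{equation}
We split $\Gamma=\Gamma_0+\Gamma_1$, where $\cT\Gamma_0=0$ and $\Gamma_0(0)=\zeta_0$.

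\smallskip\noindent
\emph{Step 2: the effect of $\Pi^\perp$.} In this step the constants may depend on $n$. If $w$ is a real divergence-free trigonometric polynomial of degree at most $2^{n+1}$, then for every $s\in\R$,
\begin{equation}\label{eq:crude}
\|wf\|_{H^s}\le C_{n,s}\|w\|_{L^2}\|f\|_{H^s},\qquad
|(w\cdot\nabla f,f)_{H^s}|\le C_{n,s}\|w\|_{L^2}\|f\|_{H^s}^2 .
\end{equation}
Both bounds are read off the Fourier series. For the second one, we symmetrize the sum and note that the weights of $H^s$ at $l$ and $l+k$ differ by at most $C_{n,s}(1+|l|)^{2s-1}$ when $|k|\le2^{n+1}$. We also have $\|u\|_{L^2}\le C\|\theta\|_{H^{-2}}$ and $\|v\|_{L^2}\le C_n\|\zeta\|_{H^{-3}}$. The right-hand sides of \eqref{eq:th-ze} are orthogonal to $E_J$ in every $H^s$, so energy estimates give
\begin{gather*}
\Big|\frac{\dd}{\dd t}\|\theta\|_{H^{-2}}\Big|\le C_n\|\theta\|_{H^{-2}}^2,\qquad
\frac{\dd}{\dd t}\|\zeta\|_{H^{-3}}\le C_n\|\theta\|_{H^{-2}}\|\zeta\|_{H^{-3}},\\
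\frac{\dd}{\dd t}\|\eta\|_{H^7}\le C_n\|\theta\|_{H^{-2}}\|\eta\|_{H^7}+C_n\|\zeta\|_{H^{-3}} .
\end{gather*}
Set $Z=1+\int_0^1\|\theta(s)\|_{H^{-2}}\dd s$, so that $\|\theta(s)\|_{H^{-2}}\le Z$ for some $s\in[0,1]$. By Gronwall's inequality and the embedding $H^7\subset C^5$,
\begin{equation*}
\sup_{0\le t\le1}\big(\|\theta\|_{H^{-2}}+\|\zeta\|_{H^{-3}}+\|\eta\|_{C^5}\big)\le e^{C_nZ}.
\end{equation*}
For $f$ with zero mean we have $\|\Pi^\perp f\|_{H^{s-1}}\le J^{-1}\|f\|_{H^s}$. Using this with $s=-4$ in the first term of $\mathcal E$, and with $s=-3$ in the second, we obtain $\|\mathcal E\|_{H^{-5}}\le J^{-1}e^{C_nZ}$. One more energy estimate, for $\cT\Gamma_1=\mathcal E$, leads to
\begin{equation}\label{eq:Gamma1}
\sup_{0\le t\le1}\big(\|\Gamma_1\|_{H^{-5}}+\|K_n\Gamma_1\|_{(n)}\big)\le\delta:=J^{-1}e^{C_nZ}.
\end{equation}
Now let $\theta(0)$ have law $\mu_J$. By Jensen's inequality and invariance, $\E e^{aZ}\le e^a\int e^{a\|\theta\|_{H^{-2}}}\dd\mu$ for every $a>0$. The last integral is finite by Fernique's theorem and does not depend on $J$. We may thus fix $J=J_n\ge2^{n+2}$ so large that
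\begin{equation}\label{eq:delta}
\|\delta\|_{L^{3p}_\mu}\le1 .
\end{equation}

\smallskip\noindent
\emph{Step 3: the main estimate.} From here on the constants are independent of $n$. Let
\begin{equation*}
A(t)=\int_0^tnM_n(\theta(s))\,\dd s\ \ge\ \int_0^t\|\nabla u(s)\|_{L^\infty}\dd s .
\end{equation*}
The flow $Y_t$ of $u$ preserves area, and $\|\nabla(\phi\circ Y_t)\|_{L^2}\le e^{A(t)}\|\nabla\phi\|_{L^2}$. Since $\la\Gamma_0(t),\phi\ra=\la\zeta_0,\phi\circ Y_t\ra$, it follows that
\begin{equation}\label{eq:Gamma0}
\|K_n\Gamma_0(t)\|_{(n)}\le C\|\Gamma_0(t)\|_{H^{-1}}\le Ce^{A(t)} .
\end{equation}
Differentiating \eqref{eq:eta} once and twice, we get the usual transport estimates
\begin{align*}
\|\eta(t)\|_{H^1}&\le C\int_0^t\big(\|\nabla u\|_{L^\infty}\|\eta\|_{H^1}+\|\cT\eta\|_{H^1}\big)\dd s,\\
\|\eta(t)\|_{H^2}&\le C\int_0^t\big(\|\nabla u\|_{L^\infty}\|\eta\|_{H^2}+\|\nabla^2u\|_{L^\infty}\|\eta\|_{H^1}+\|\cT\eta\|_{H^2}\big)\dd s .
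\end{align*}
Here $\|\nabla^2u\|_{L^\infty}\le C2^n\|\nabla u\|_{L^\infty}$. We add the first line to $4^{-n}$ times the second, and use \eqref{eq:eta}, \eqref{eq:comm}, \eqref{eq:Gamma1} and \eqref{eq:Gamma0}. This gives
\begin{equation*}
\|\eta(t)\|_{(n)}\le C\int_0^t\big(nM_n(\theta)\|\eta\|_{(n)}+e^{A}+\delta\big)\dd s,
\end{equation*}
whence $\|\eta(t)\|_{(n)}\le C(1+\delta)e^{C_1A(t)}$ for a constant $C_1\ge1$. Since $\zeta=\Gamma_0+\Gamma_1-\eta\cdot\nabla\theta$, estimate \eqref{eq:test} now yields, for every trigonometric polynomial $\phi$,
\begin{equation*}
|\la\zeta(t),\phi\ra|\le C_\phi(1+\delta)\big(1+nM_n(\theta(t))\big)e^{C_1A(t)} .
\end{equation*}
By the chain rule, $\la\D F_t(\theta(0)),\zeta_0\ra=\sum_l(\partial_l\varphi)\la\zeta(t),\phi_l\ra$. The supremum over $\zeta_0$ gives
\begin{equation}\label{eq:ptw}
\|\D F_t(\theta(0))\|_{H^1}\le C_F(1+\delta)\big(1+nM_n(\theta(t))\big)e^{C_1A(t)} .
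\end{equation}

It remains to average \eqref{eq:ptw}, which we do as in Cruzeiro \cite{Cru83}. If $3pC_1t\le1$, then Jensen's inequality, invariance and Lemma \ref{lem:M} show that
\begin{equation*}
\E e^{3pC_1A(t)}\le\frac1t\int_0^t\E e^{3pC_1t\,nM_n(\theta(s))}\dd s\le Ce^{3pC_0C_1tn}.
\end{equation*}
We apply H\"older's inequality to the three factors in \eqref{eq:ptw}. By \eqref{eq:delta} and Lemma \ref{lem:M},
$\|\D F_t\|_{L^p_\mu(H^1)}\le C_{F,p}\,n\,e^{C_0C_1tn}$.
This proves \eqref{eq:grad} if we choose $t_0$ with $3pC_1t_0\le1$ and $C_0C_1t_0\le(\log2)/32$.
\end{proof}

\section{Uniqueness of admissible solutions}\label{sec:uniq}

\subsection{A commutator estimate on the Gaussian space}

\begin{lemma}\label{lem:GC}
For $2\le p<\infty$, $\tau>0$ and $V\in\cA_J$,
\begin{equation*}
\|\cB_{n,J}P_\tau V-P_\tau\cB_{n,J}V\|_{L^p_\mu}\le C_p\,\tau^{1/8}\,\|\D V\|_{L^{2p}_\mu(H^1)} .
\end{equation*}
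\end{lemma}

\begin{proof}
We first derive the identity of \cite{AT14} in our setting. Since $\mu_J$ is invariant, $\cB_{n,J}G$ has zero mean for every $G\in\cA_J$. By the Leibniz rule, $\cB_{n,J}$ is therefore skew-symmetric. Fix $G\in\cA_J$, and for $0<s<\tau$ put
\begin{equation*}
V_s=P_sV,\qquad G_s=P_{\tau-s}G,\qquad f=\D V_s,\qquad g=\D G_s .
\end{equation*}
Skew-symmetry and \eqref{eq:Dir} give
\begin{align*}
\frac{\dd}{\dd s}\E[G_s\,\cB_{n,J}V_s]&=-\E[\cL G_s\;\cB_{n,J}V_s]-\E[\cL V_s\;\cB_{n,J}G_s]\\
&=\E\la\Lambda^3g,\D\cB_{n,J}V_s\ra+\E\la\Lambda^3f,\D\cB_{n,J}G_s\ra .
\end{align*}
For $\theta\in E_J$ we have $\cB_{n,J}V_s=\la\theta,K_n\theta\cdot\nabla f\ra$. Hence, for $w\in E_J$ and $u=K_n\theta$,
\begin{equation*}
\la w,\D\cB_{n,J}V_s\ra=\la w,u\cdot\nabla f\ra+\la\theta,K_nw\cdot\nabla f\ra+\la w,\cB_{n,J}f\ra,
\end{equation*}
where $\cB_{n,J}$ acts on each coordinate of $f$. The same formula holds for $G_s$ and $g$. The terms containing second derivatives add up to $\cB_{n,J}\la\Lambda^3f,g\ra$, which has zero mean. The other terms form $\cQ_\theta(f,g)$. Integrating in $s$ and using the symmetry of $P_\tau$, we obtain
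\begin{equation}\label{eq:AT}
\E\big[G\,(\cB_{n,J}P_\tau V-P_\tau\cB_{n,J}V)\big]=\int_0^\tau\!\!\int\cQ_\theta(\D P_sV,\D P_{\tau-s}G)\,\mu_J(\dd\theta)\,\dd s .
\end{equation}

Now we apply Lemma \ref{lem:Q} and H\"older's inequality with exponents $2p$, $2p$ and $p'=p/(p-1)$. We bound $M_1$ by Lemma \ref{lem:M}, the gradient of $P_sV$ by \eqref{eq:OU1}, and that of $P_{\tau-s}G$ by \eqref{eq:OU2}. The absolute value of \eqref{eq:AT} is then at most
\begin{equation*}
C_p\|\D V\|_{L^{2p}_\mu(H^1)}\|G\|_{L^{p'}_\mu}\int_0^\tau\Big(s^{-\frac38}(\tau-s)^{-\frac12}+s^{-\frac16}(\tau-s)^{-\frac{17}{24}}\Big)\dd s .
\end{equation*}
The integral equals $C\tau^{1/8}$. The lemma follows because $\cA_J$ is dense in $L^{p'}(\mu_J)$.
\end{proof}

\subsection{Approximate solutions of the Liouville equation}

The formula $\cB V=\la B,\D V\ra$ makes sense for $V\in\cA_J$, and we use it for such functions as well.

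\begin{proposition}\label{prop:U}
For every $p\in[2,\infty)$ there is $t_0>0$ with the following property. For $F\in\cC$ and all large $n$, there are functions $U^n_t\in\cA_{J_n}$, smooth in $(t,\theta)$, such that for $0\le t\le t_0$,
\begin{equation}\label{eq:U1}
\|U_0^n-F\|_{L^p_\mu}\le C_{F,p}2^{-n},\qquad\|U^n_t\|_{L^p_\mu}\le\|F\|_{L^p_\mu},\qquad\|\D U^n_t\|_{L^p_\mu(H^1)}\le C_{F,p}2^{n/16},
\end{equation}
and the remainder $R^n_t=\cB U^n_t-\partial_tU^n_t$ satisfies
\begin{equation}\label{eq:U2}
\|R^n_t\|_{L^p_\mu}\le C_{F,p}2^{-n/16}.
\end{equation}
\end{proposition}

\begin{proof}
Take $t_0$, $J=J_n$ and $F_t$ from Proposition \ref{prop:grad} with exponent $2p$, and set
\begin{equation*}
\tau=2^{-n},\qquad U^n_t=P_\tau F_t .
\end{equation*}
Then $\|U^n_0-F\|_{L^p_\mu}\le\tau\|\cL F\|_{L^p_\mu}$, and $\cL F$ does not depend on $J$ once $F=F\circ\Pi_J$. The second bound in \eqref{eq:U1} holds because $P_\tau$ is a contraction and $\mu_J$ is invariant. The third follows from \eqref{eq:OU1} and \eqref{eq:grad}. By \eqref{eq:Koop},
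\begin{equation*}
R^n_t=\la B-B_{n,J},\D P_\tau F_t\ra+(\cB_{n,J}P_\tau-P_\tau\cB_{n,J})F_t .
\end{equation*}
We estimate the first term by \eqref{eq:B-Bn} and by \eqref{eq:OU1} with $\sigma=3$, and the second by Lemma \ref{lem:GC}. This gives
\begin{equation*}
\|R^n_t\|_{L^p_\mu}\le C_p\big(2^{-n}\tau^{-2/3}+\tau^{1/8}\big)\|\D F_t\|_{L^{2p}_\mu(H^1)}\le C_{F,p}\big(2^{-n/3}+2^{-n/8}\big)2^{n/16},
\end{equation*}
which is \eqref{eq:U2}.
\end{proof}

\subsection{Pathwise uniqueness}

\begin{proposition}\label{prop:uniq}
Two admissible solutions, defined on the same probability space and with the same initial value, coincide almost surely. Moreover, if $\theta$ is an admissible solution, then each $\theta(t)$ is almost surely equal to a Borel function of $\theta(0)$.
\end{proposition}

\begin{proof}
We may assume that the solutions satisfy Definition \ref{def:sol} with the same exponent $r\le2$. Apply Proposition \ref{prop:U} with $p=r/(r-1)$. Let $\theta$ be one of the solutions, $F\in\cC$ and $t\le\min\{t_0,T\}$. The function $U^n$ is smooth and depends on finitely many Fourier coefficients, and by \eqref{eq:int} these coefficients are absolutely continuous along $\theta$. The chain rule gives, almost surely,
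\begin{equation}\label{eq:chain}
U^n_0(\theta(t))-U^n_t(\theta(0))=\int_0^tR^n_{t-s}(\theta(s))\,\dd s .
\end{equation}
By H\"older's inequality, \eqref{eq:U1} and \eqref{eq:U2},
\begin{equation*}
\E\big|F(\theta(t))-U^n_t(\theta(0))\big|\le C_{F,p}\,2^{-n/16}\sup_{s\le T}\|\rho_s\|_{L^r_\mu}.
\end{equation*}
Thus $F(\theta(t))$ is the limit in $L^1$ of $U^n_t(\theta(0))$, and the functions $U^n_t$ are the same for both solutions. Taking for $F$ the arctangents of the real and imaginary parts of the Fourier coefficients, we obtain both assertions at each time $t\le\min\{t_0,T\}$. Since $t_0$ depends only on $r$, we can repeat the argument from the times $t_0,2t_0,\dots$. By continuity, two solutions that agree almost surely at each time have the same paths.
\end{proof}

\section{The global flow and the particle limit}\label{sec:flow}

\subsection{Compactness of the approximations}

The following lemma is a form of the compactness argument in \cite{AC90,Fla18}.

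\begin{lemma}\label{lem:tight}
Let $(\theta^\nu)_{\nu\ge1}$ be random elements of $C(\R;\cX)\cap H^1_{\mathrm{loc}}(\R;H^{-3})$. Assume that
\begin{enumerate}[(a)]
\item $\sup_\nu\E\|\theta^\nu\|_{H^1(-T,T;H^{-3})}^2<\infty$ for every $T$;
\item for every $t$, the Fourier coefficients of $\theta^\nu(t)$ converge jointly in law to those of the white noise;
\item for every $T$ and every trigonometric polynomial $\phi$,
\begin{equation*}
\lim_{n\to\infty}\limsup_{\nu\to\infty}\int_{-T}^T\E\big|\la\partial_t\theta^\nu-B_n(\theta^\nu),\phi\ra\big|\,\dd t=0 .
\end{equation*}
\end{enumerate}
Then the sequence is tight in $C(\R;\cX)$. Every limit in law has law $\mu$ at each time, and almost surely satisfies \eqref{eq:int} for all $t\in\R$.
\end{lemma}

\begin{proof}
Tightness follows from (a), since $H^1(-T,T;H^{-3})$ embeds compactly in $C([-T,T];H^{-4})$. Let $\theta$ be a limit in law. By (b), $\theta(t)$ has law $\mu$. The function $\la B_n(\cdot),\phi\ra$ is a polynomial in finitely many Fourier coefficients. Hence
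\begin{equation*}
\min\Big\{1,\Big|\la\theta(t)-\theta(0),\phi\ra-\int_0^t\la B_n(\theta(s)),\phi\ra\,\dd s\Big|\Big\}
\end{equation*}
is a bounded continuous function of the path, and by (c) its expectation tends to zero as $n\to\infty$. By \eqref{eq:B-Bn} we may replace $B_n$ by $B$ in this limit. We obtain \eqref{eq:int} for rational $t$, and then for all $t$ by continuity.
\end{proof}

\begin{lemma}\label{lem:approx}
The Galerkin approximations \eqref{eq:Gal}, with $\theta_0$ of law $\mu$, and the processes $\theta^N$ of Theorem \ref{thm:part} both satisfy the assumptions of Lemma \ref{lem:tight}.
\end{lemma}

\begin{proof}
As for \eqref{eq:trunc}, the solution $\theta^J(t)$ of \eqref{eq:Gal} has law $\mu_J$ at each time. This gives (b), and (a) follows from \eqref{eq:chaos}. Fix $q$ and $n$, and let $J$ be large. In the $q$-th Fourier coefficient of $\partial_t\theta^J-B_n(\theta^J)$, the terms with $|k|\le2^n$ cancel. By \eqref{eq:chaos}, this coefficient is $O(2^{-n}|q|)$ in $L^2_\mu$, which gives (c).

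We turn to the particles. Their flow preserves the uniform measure, so the $X_i(t)$ are independent and uniform at each time. Then (b) is the central limit theorem, and $\E|\widehat{\theta^N}(t,k)|^2=1$ for $k\ne0$. For a divergence-free field $w\in L^2$ with zero mean, put
\begin{equation*}
I_N(w,\phi)=\frac1N\sum_{i\ne j}w(X_i-X_j)\cdot\nabla\phi(X_i).
\end{equation*}
The function $w(x-y)\cdot\nabla\phi(x)$ has zero mean in $y$ because $w$ has zero mean, and zero mean in $x$ because $\divg w=0$. The terms indexed by $(i,j)$ and $(i',j')$ are therefore orthogonal unless $\{i,j\}=\{i',j'\}$. It follows that
\begin{equation}\label{eq:Ustat}
\E|I_N(w,\phi)|^2\le2\|w\|_{L^2}^2\|\nabla\phi\|_{L^\infty}^2 .
\end{equation}
By \eqref{eq:part} we have $\la\partial_t\theta^N,\phi\ra=I_N(W_N,\phi)$. Hence $\E|\partial_t\widehat{\theta^N}(t,k)|^2\le C|k|^2$, and (a) follows. Finally, $K_n\theta^N=N^{-1/2}\sum_j(S_nW)(\cdot-X_j)$ is divergence-free, so that
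\begin{equation*}
\la B_n(\theta^N),\phi\ra=\la\theta^N,K_n\theta^N\cdot\nabla\phi\ra=I_N(S_nW,\phi)+(S_nW)(0)\cdot\frac1N\sum_i\nabla\phi(X_i).
\end{equation*}
Together with \eqref{eq:Ustat}, this gives
\begin{equation*}
\E\big|\la\partial_t\theta^N-B_n(\theta^N),\phi\ra\big|\le C_\phi\|W_N-S_nW\|_{L^2}+C_{\phi,n}N^{-1/2}.
\end{equation*}
Letting $N\to\infty$ and then $n\to\infty$ proves (c).
\end{proof}

\subsection{Proof of Theorems \ref{thm:flow} and \ref{thm:part}}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Lemmas \ref{lem:tight} and \ref{lem:approx} provide a process $\theta$ on $\R$ that solves \eqref{eq:int} and has law $\mu$ at each time. By Proposition \ref{prop:uniq}, applied in both time directions, its values at rational times are almost surely Borel functions of $\theta(0)$. These values generate the Borel $\sigma$-algebra of $C(\R;\cX)$. Hence $\theta=\Phi(\theta(0))$ almost surely for a Borel map $\Phi$. By construction $\Phi_t$ preserves $\mu$, and $\Phi(\theta_0)$ starts at $\theta_0$ and solves \eqref{eq:int} for $\mu$-almost every $\theta_0$.

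For fixed $s$, the processes $t\mapsto\Phi_{t+s}$ and $t\mapsto\Phi_t\circ\Phi_s$ are admissible solutions on $(\cX,\mu)$ with the same initial value. They therefore coincide. Next, for $2\le p<\infty$,
\begin{equation*}
\|\Phi_t-\Phi_s\|_{L^p_\mu(H^{-3})}\le|t-s|\,\|B\|_{L^p_\mu(H^{-3})},\qquad\|\Phi_t\|_{L^p_\mu(H^{-1-\epsilon/2})}\le C_{p,\epsilon}.
\end{equation*}
By interpolation, $\|\Phi_t-\Phi_s\|_{L^p_\mu(H^{-1-\epsilon})}\le C_{p,\epsilon}|t-s|^\kappa$, where $\kappa>0$ depends only on $\epsilon$. Kolmogorov's criterion with $p>1/\kappa$ gives continuity in $H^{-1-\epsilon}$.

(1) If $\theta(0)$ has law $\rho_0\mu$, then $\Phi_t(\theta(0))$ has law $(\rho_0\circ\Phi_{-t})\mu$, and this density has the same $L^r_\mu$ norm as $\rho_0$. Thus $\Phi(\theta(0))$ is an admissible solution, and Proposition \ref{prop:uniq} applies.

(2) The pairs $(\theta^J,\Phi(\theta_0))$ are tight. By Lemmas \ref{lem:tight} and \ref{lem:approx}, every limit in law is a pair of admissible solutions. They have the same initial value, since $\Pi_J\theta_0\to\theta_0$ in $\cX$. By Proposition \ref{prop:uniq}, every limit is concentrated on the diagonal. So the distance between $\theta^J$ and $\Phi(\theta_0)$ tends to zero in law, and hence in probability. This is the argument of Gy\"ongy and Krylov \cite{GK96}.

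(3) By \eqref{eq:B-Bn}, the operator $\cB$ inherits skew-symmetry on $\cC$ from $\cB_{n,J}$. We must show that the ranges of $1\pm\cB$ are dense, and by Remark \ref{rem:m} it suffices to treat one sign. Suppose that $\rho\in L^2_\mu$ satisfies $\E[\rho\,\cB F]=\E[\rho F]$ for all $F\in\cC$. By a cutoff and dominated convergence, this identity extends to all $F\in\cA_J$. Take $U^n_t$ from Proposition \ref{prop:U} with $p=2$. Then
\begin{equation*}
\frac{\dd}{\dd t}\E[\rho\,U^n_t]=\E[\rho\,U^n_t]-\E[\rho R^n_t],
\end{equation*}
so that $\E[\rho\,U^n_{t_0}]\to e^{t_0}\E[\rho F]$. By \eqref{eq:U1}, we get $e^{t_0}|\E[\rho F]|\le\|\rho\|_{L^2_\mu}\|F\|_{L^2_\mu}$ for all $F\in\cC$. Since $\cC$ is dense and $t_0$ does not depend on $F$, it follows that $\rho=0$.

(4) It suffices to consider $0\le t\le t_0$ and large $L$. We use Proposition \ref{prop:U} with $p=2$. By \eqref{eq:chain} and the invariance of $\mu$,
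$\|F\circ\Phi_t-U^n_t\|_{L^2_\mu}\le C_F2^{-n/16}$.
The Gaussian Poincar\'e inequality in the frequencies $|k|>L$ gives
\begin{equation*}
\big\|U^n_t-\E[U^n_t\mid\Pi_L\theta_0]\big\|_{L^2_\mu}\le\|(\mathrm{Id}-\Pi_L)\D U^n_t\|_{L^2_\mu(L^2)}\le C_FL^{-1}2^{n/16}.
\end{equation*}
Conditional expectation is a contraction on $L^2_\mu$, so the claim follows by choosing $n$ with $2^{n/16}$ comparable to $L^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:part}]
By Lemmas \ref{lem:tight} and \ref{lem:approx}, the sequence $\theta^N$ is tight, and every limit $\theta$ is an admissible solution in both time directions with $\theta(0)$ of law $\mu$. By Theorem \ref{thm:flow}(1), $\theta=\Phi(\theta(0))$. All limits therefore have the same law, and the whole sequence converges. If $\theta^N(0)\to\theta_0$ in probability, the proof of Theorem \ref{thm:flow}(2) applies without change to the pairs $(\theta^N,\Phi(\theta_0))$.
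\end{proof}

\section{Commutator estimates: proof of Lemmas \ref{lem:comm} and \ref{lem:Q}}\label{sec:comm}

Throughout this section we write $f_j=\Delta_jf$ and $u=K_n\theta$.

\subsection{Proof of Lemma \ref{lem:comm}}

Let $M=M_n(\theta)$ and $a_i=2^i\|\eta_i\|_{L^2}$. We first note that
\begin{equation}\label{eq:l1}
\sum_{i\ge0}\sqrt{n+i}\;a_i\lesssim n\|\eta\|_{(n)} .
\end{equation}
Indeed, by the Cauchy--Schwarz inequality the terms with $i\le2n$ contribute $O(n\|\eta\|_{H^1})$. Since $a_i\lesssim2^{-i}\|\eta\|_{H^2}$, the other terms contribute $O(\sqrt n\,4^{-n}\|\eta\|_{H^2})$. From \eqref{def:M} we also have
\begin{equation}\label{eq:Sth}
\|S_i\theta\|_{L^\infty}\lesssim2^i\sqrt{n+i}\;M .
\end{equation}
Separating the pairs $(\eta_i,\theta_j)$ with $i\le j-4$ from the others, and using $\divg\eta=0$, we write
\begin{align*}
[\eta\cdot\nabla,K_n]\theta&=\sum_{j\ge4}[S_{j-4}\eta\cdot\nabla,K_n]\theta_j+\sum_{i\ge0}\eta_i\cdot\nabla S_{i+3}u-\sum_{i\ge0}K_n\divg(\eta_i\,S_{i+3}\theta)\\
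&=:\mathrm I+\mathrm{II}-\mathrm{III}.
\end{align*}

For $\mathrm I$, both $\theta_j$ and $S_{j-4}\eta\cdot\nabla\theta_j$ have spectrum in $\{2^{j-2}\le|k|\le2^{j+2}\}$. Hence only the indices $j\le n+2$ contribute, and in the $j$-th term we may multiply the symbol of $K_n$ by $\psi(2^{-j}\xi)$. By \eqref{hyp:m} and scaling, the resulting kernel $h$ satisfies $\||y|h\|_{L^1}\lesssim2^{-3j}$. Thus \eqref{eq:ker} gives
\begin{equation*}
\|[S_{j-4}\eta\cdot\nabla,K_n]\theta_j\|_{L^2}\lesssim2^{-3j}\|\nabla\eta\|_{L^2}\|\nabla\theta_j\|_{L^\infty}\lesssim2^{-j}\sqrt n\,M\|\eta\|_{H^1}.
\end{equation*}
There are at most $n$ terms, so \eqref{eq:sum} yields $\|\mathrm I\|_{H^1}\lesssim nM\|\eta\|_{H^1}$.

For $\mathrm{II}$, the $i$-th term has spectrum in $\{|k|\le2^{i+5}\}$, and its $L^2$ norm is at most $nM\|\eta_i\|_{L^2}$. Applying \eqref{eq:sum} with $s=1$ and $s=2$, we get $\|\mathrm{II}\|_{(n)}\lesssim nM\|\eta\|_{(n)}$.

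For $\mathrm{III}$, the operator $K_n\divg$ maps $L^2$ to $H^1$ uniformly in $n$. By \eqref{eq:Sth} and \eqref{eq:l1},
\begin{equation*}
\|\mathrm{III}\|_{H^1}\lesssim\sum_{i\ge0}\|\eta_i\|_{L^2}\|S_{i+3}\theta\|_{L^\infty}\lesssim M\sum_{i\ge0}\sqrt{n+i}\;a_i\lesssim nM\|\eta\|_{(n)} .
\end{equation*}
Both $\mathrm I$ and $\mathrm{III}$ have spectrum in $\{|k|\le2^{n+4}\}$, where the norms $\|\cdot\|_{(n)}$ and $\|\cdot\|_{H^1}$ are uniformly equivalent. This proves \eqref{eq:comm}.

For \eqref{eq:test}, choose $l\ge2$ so that $\phi$ has degree at most $2^{l-1}$. Then $\eta_i\cdot\nabla\phi$ has spectrum in $\{|k|\le2^{i+l}\}$, and
\begin{equation*}
|\la\eta\cdot\nabla\theta,\phi\ra|\le\sum_{i\ge0}|\la S_{i+l}\theta,\eta_i\cdot\nabla\phi\ra|\le C_\phi M\sum_{i\ge0}\sqrt{n+i}\;a_i .
\end{equation*}
We conclude by \eqref{eq:l1}. \qed

\subsection{Proof of Lemma \ref{lem:Q}}

Let $\epsilon=1/16$ and $M=M_1(\theta)$. By \eqref{def:M} and \eqref{hyp:m}, uniformly in $n$,
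\begin{equation}\label{eq:uth}
\|S_j\theta\|_{L^\infty}\lesssim2^{(1+\epsilon)j}M,\qquad\|u_j\|_{L^\infty}\lesssim2^{(\epsilon-1)j}M,\qquad\|\nabla S_ju\|_{L^\infty}\lesssim2^{\epsilon j}M .
\end{equation}
The form $\cQ_\theta$ is symmetric, and
\begin{equation*}
\sum_i2^i\|f_i\|_{L^2}\lesssim\|f\|_{H^{3/2}},\qquad\sum_j2^{(2+\epsilon)j}\|g_j\|_{L^2}\lesssim\|g\|_{H^{17/8}} .
\end{equation*}
It is therefore enough to show that
\begin{equation}\label{eq:Qij}
|\cQ_\theta(f_i,g_j)|\lesssim M\,2^i\,2^{(2+\epsilon)j}\|f_i\|_{L^2}\|g_j\|_{L^2}\qquad\text{for } i\le j .
\end{equation}

The products of $f_i$ and $g_j$ that occur in \eqref{def:Q} have spectrum in $\{|k|\le2^{j+2}\}$. So we may replace $\theta$ by $S_{j+2}\theta$ in the last term of \eqref{def:Q}. Since $K_n\Lambda^3$ has order one, \eqref{eq:uth} bounds this term by $CM2^{(1+\epsilon)j}2^{i+j}\|f_i\|_{L^2}\|g_j\|_{L^2}$, as required.

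Let $\cQ'$ denote the sum of the first two terms. If $i\le j-4$, only the blocks $u_l$ with $|l-j|\le3$ contribute, and \eqref{eq:uth} gives
\begin{equation*}
|\cQ'|\lesssim M2^{(\epsilon-1)j}\big(2^{3i+j}+2^{3j+i}\big)\|f_i\|_{L^2}\|g_j\|_{L^2},
\end{equation*}
which is bounded by the right-hand side of \eqref{eq:Qij}.

If $j-3\le i\le j$, we replace $u$ by $w=S_{j+2}u$. Let $T_j$ be the Fourier multiplier with symbol $|\xi|^3\psi(2^{-j}\xi)$. Since $f$ and $g$ have zero mean, $T_j$ agrees with $\Lambda^3$ on $f_i$ and on $g_j$. As $\divg w=0$,
\begin{equation*}
\cQ'=\la T_jf_i,w\cdot\nabla g_j\ra-\la f_i,w\cdot\nabla T_jg_j\ra=-\la f_i,[w\cdot\nabla,T_j]g_j\ra .
\end{equation*}
The kernel $h$ of $T_j$ satisfies $\||y|h\|_{L^1}\lesssim2^{2j}$. By \eqref{eq:ker} and \eqref{eq:uth}, we get $|\cQ'|\lesssim M2^{(3+\epsilon)j}\|f_i\|_{L^2}\|g_j\|_{L^2}$. This gives \eqref{eq:Qij}, since $2^j\le2^{i+3}$. \qed

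\section{Appendix: proof of Lemma \ref{lem:M}}

Let $f$ be a real centered Gaussian trigonometric polynomial of degree at most $L\ge1$, with $\E f(x)^2\le\sigma^2$ for all $x$. By Bernstein's inequality, $\|f\|_{L^\infty}$ is at most twice the maximum of $|f|$ over a fixed grid of $CL^2$ points. Hence
\begin{equation}\label{eq:tail}
\mathbb P\big(\|f\|_{L^\infty}>\lambda\sigma\big)\le CL^2e^{-\lambda^2/8}.
\end{equation}

Let $\theta$ have law $\mu_J$. The function $2^{-j}\Delta_j\theta$ has degree at most $2^{j+1}$ and variance at most $C$. Each component of $\nabla S_jK_n\theta$ has degree at most $2^{n+1}$, and variance at most $C\sum_{0<|k|\le2^{n+1}}|k|^{-2}\le Cn$. Moreover $S_jK_n=K_n$ for $j\ge n+1$. By \eqref{eq:tail}, there is $c>0$ such that
\begin{equation*}
\mu_J(M_n>\lambda)\le C\sum_{j\ge0}4^je^{-2c\lambda^2(n+j)}+Cn4^ne^{-2c\lambda^2n}\le Ce^{-c\lambda^2n}\qquad\text{for }\lambda\ge C_0,
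\end{equation*}
provided that $C_0\ge2/c$ is large enough. The moment bounds follow at once. For $0\le a\le1$ we obtain
\begin{equation*}
\int e^{anM_n}\dd\mu_J\le e^{C_0an}+C\int_{C_0}^\infty n\,e^{n\lambda-cn\lambda^2}\dd\lambda\le e^{C_0an}+C\int_{0}^\infty ne^{-n\lambda}\dd\lambda\le Ce^{C_0an},
\end{equation*}
which completes the proof. \qed

\end{document}
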